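\documentclass[leqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand\C{\mathbb C}\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}
\newcommand\cO{\mathcal O}\newcommand\cM{\mathcal M}\newcommand\cF{\mathcal F}
\newcommand\cS{\mathcal S}\newcommand\cN{\mathcal N}\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}\newcommand\cJ{\mathcal J}\newcommand\cY{\mathcal Y}
\newcommand\fa{\mathfrak a}\newcommand\fb{\mathfrak b}\newcommand\fj{\mathfrak j}
\newcommand\fm{\mathfrak m}\newcommand\fg{\mathfrak g}
\newcommand\tS{{\widetilde S}}\newcommand\tM{\widetilde{\mathcal M}}
\newcommand\NL{\mathsf{NL}}\newcommand\vir{\mathrm{vir}}\newcommand\dbar{\bar\partial}
\newcommand\RHom{R\mathcal Hom}
\DeclareMathOperator\ch{ch}\DeclareMathOperator\Div{Div}\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\Hilb{Hilb}
\DeclareMathOperator\Res{Res}\DeclareMathOperator\per{per}
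\newtheorem{Main}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}

\begin{document}
\title{Rank $r$ DT theory from Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be any projective Calabi-Yau 3-fold. We give a closed formula for its rank 1 DT invariants in terms of the Dedekind $\eta$-function and the Noether-Lefschetz numbers of the smooth surfaces in $|\cO_X(n)|$, $n\gg0$. So the periods of these surfaces determine the DT invariants of $X$ in every rank, and its Gromov-Witten invariants in every genus.

The method is to twist 2-dimensional sheaves by classes in $H^2(\cO)$ of their supports, and then to use multiplier ideals to show that singular supports no longer contribute.
\end{abstract}
\maketitle

Let $X$ be a smooth complex projective 3-fold with $K_X\cong\cO_X$ and $H^1(\cO_X)=0$, and let $\cO(1)$ be very ample, with first Chern class $H$. Feyzbakhsh and Thomas \cite{FT1,FT2} reduced the DT theory of $X$ to counts of 2-dimensional sheaves. They assumed a Bogomolov-Gieseker inequality, a sufficient form of which is now a theorem of Li, Liu, Perry and Zhao \cite{LLPZ}.

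These counts are expected to be mock modular. Feyzbakhsh and Thomas proposed that the reason should be a formula for them in terms of Noether-Lefschetz theory and the $\eta$-function. The obstacle is that the sheaves live on arbitrarily singular surfaces, while Noether-Lefschetz theory sees only smooth ones. We prove such a formula on every $X$, for a set of classes large enough to determine all the other invariants.

Let $P:=|\cO(n)|$. Its cotangent space at a surface $\iota\colon S\hookrightarrow X$ is $H^2(\cO_S)$. Fix $\beta$ in the image of $H^4(X,\Z)\to H^4(X,\Q)$, an integer $k$, and a generic $C^\infty$ section $\theta$ of $T^*P$. The \emph{Noether-Lefschetz number} $\NL_{k,\beta}$ is the signed count of the pairs consisting of a \emph{smooth} $S\in P$ and a class $\gamma\in H^2(S,\Z)$ with
\begin{equation}\label{count}
\iota_*\gamma=\beta,\qquad \gamma\cdot(\gamma+K_S)=-2k,\qquad \gamma^{0,2}=\theta(S).
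\end{equation}
By a theorem of Schnell \cite{Sc}, recalled in Section \ref{NLsec}, this is finite and independent of $\theta$.

Let $I_{k,\beta}$ be the DT invariant of the Hilbert scheme $I_k(X,\beta)$ of subschemes $C\subset X$ with $[C]=\beta$ and $\chi(\cO_C)=k$. Set
$$
\tau:=\#H^2(X,\Z)_{\mathrm{tors}},\qquad e_n:=n^3H^3+nH\cdot c_2(X),\qquad \chi_k:=\chi(\cO(n))-nH\cdot\beta-k.
$$
Here $e_n$ is the Euler number of a smooth $S\in P$.

\begin{Main}\label{main}
Fix $\beta$ and $m$. Then for all $n\gg0$,
$$
\sum_{k}\NL_{k,\beta}\,q^k\ \equiv\ \tau\prod_{i\ge1}(1-q^i)^{e_n}\ \sum_k(-1)^{\chi_k-1}\chi_k\,I_{k,\beta}\,q^k \mod q^{m+1}.
$$
\end{Main}

In particular both sums are bounded below. The formula accounts even for curves which lie on no smooth surface, such as the first order neighbourhood of a line in a general quintic. Combined with \cite{FT3,LLPZ} and the MNOP correspondence \cite{Pa} it gives the following.

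\begin{Main}\label{all}
Every generalised DT invariant $\mathsf J(v)$ counting Gieseker semistable sheaves on $X$, in any rank $r\ge0$, is a universal polynomial in the Noether-Lefschetz numbers of $|\cO(n)|$ for $n\gg0$. The Noether-Lefschetz numbers also determine the Gromov-Witten invariants of $X$ in all genera and all nonzero curve classes modulo torsion.
\end{Main}

The coefficients of the polynomial depend only on $n$, $v$, the polarisations and topological data of $X$. Read in the other direction, Theorem \ref{main} evaluates the virtual numbers of Hodge classes which motivated \cite{Sc}, following a question of Maulik. For instance $\NL_{0,0}=(-1)^N\tau(N+1)$, where $N=\dim P$, and the virtual number of $(-2)$-classes with $\iota_*\gamma=0$ is
$$
\NL_{1,0}\ =\ (-1)^N\tau\big(Ne(X)-(N+1)e_n\big).
$$

Formulae of this kind are known for the fibre classes of K3 fibrations, by Maulik-Pandharipande \cite{MP} and Gholampour-Sheshmani \cite{GS}. For ample divisors their general shape goes back to the physics of \cite{MSW,DM}. Sheshmani's recent papers \cite{Sh} study modularity for the hyperplane class of the quintic, analysing the Behrend function on singular sections. Our surfaces have unbounded degree and may be reducible or nonreduced, so we need an argument which does no calculation on a singular surface.

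\subsection*{Twisted sheaves}
A class $\xi\in H^2(\cO_S)$ defines a gerbe $\exp(2\pi i\xi)$ on $S$. When $S$ is smooth, the classes $\gamma$ with $\gamma^{0,2}=\xi$ correspond to the line bundles twisted by this gerbe. So we perturb a moduli space of 2-dimensional sheaves in the way that $\theta$ perturbs the Noether-Lefschetz locus, by letting the sheaves become twisted. The result is an analytic moduli space whose virtual cycle pushes down to a middle dimensional cycle near the zero section of $T^*P$. Its intersection with the zero section is the DT invariant. Over smooth surfaces it is a sum of the graphs of the sections $\gamma^{0,2}$, weighted by Euler numbers of Hilbert schemes of points.

\subsection*{Singular surfaces}
It remains to exclude components of the cycle which lie over a subvariety $Z\subset P$ of singular surfaces. The twists that occur on an integral $S$ have at most $\delta(S)$ moduli, where $\delta(S)$ is the number of holomorphic 2-forms lost on resolving $S$. The Calabi-Yau condition gives $\delta(S)\le\operatorname{codim}Z$ for general $S\in Z$, an analogue of Ng\^o's $\delta$-regularity \cite{Ng}. We need the inequality to be strict. This is false in general, but we prove it when $\operatorname{codim}Z=O(n)$. Deeper strata are excluded by the description of the moduli space in \cite{FT1}.

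\subsection*{Plan}
Section \ref{NLsec} defines the Noether-Lefschetz numbers and Section \ref{sing} proves the strict inequality. We construct the virtual cycle in Section \ref{twist} and compute it in Section \ref{smooth}. Section \ref{limits} shows that it sees every class $\gamma$ which it should, and deduces Theorems \ref{main} and \ref{all}. The moduli space of twisted sheaves is built in Appendix \ref{app}.

\subsection*{Outlook}
We do not prove the S-duality conjecture. In the range of Theorem \ref{main} we replace its DT invariants by intersection numbers of the type which the theta series of \cite{KM,Ga} compute for compact families. The behaviour of those theta series along the discriminant remains to be understood. We also expect corrections to Theorem \ref{main} once $m$ has order $n^2$, since the strict inequality fails on the locus of surfaces containing a hyperplane section.

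\section{Noether-Lefschetz numbers}\label{NLsec}
Fix a holomorphic volume form $\Omega$ and write $R_k:=H^0(\cO(k))$. Let $p\colon\cS\to P$ be the universal surface and $U\subset P$ the locus of smooth surfaces. For any $S=\{s=0\}$ in $P$, the map $f\mapsto\Res(f\Omega/s)$ identifies $\cO_S(n)$ with $\omega_S$. Hence
$$
H^1(\cO_S)=0,\qquad p_*\omega_{\cS/P}\cong T_P,\qquad R^2p_*\cO_\cS\cong T^*P,
$$
compatibly with base change. On any complex space we write $\gamma^{0,2}$ for the image in $H^2(\cO)$ of an integral class $\gamma$.

Let $\Lambda_{k,\beta}\to U$ be the covering space of pairs $(S,\gamma)$ satisfying the first two equations of \eqref{count}. It has a holomorphic period map
$$
\per\colon\Lambda_{k,\beta}\longrightarrow T^*U,\qquad(S,\gamma)\longmapsto(S,\gamma^{0,2}).
$$

\begin{Thm}[Schnell]\label{schnell}
The map $\per$ extends to a finite holomorphic map $\overline\Lambda_{k,\beta}\to T^*P$ from a normal complex space. The preimage of $T^*U$ is $\Lambda_{k,\beta}$, and it is dense.
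\end{Thm}

\begin{proof}
Take a polarised integral variation of Hodge structure of weight 0 on $U$, and let $(\mathsf M,F)$ be the filtered $\mathcal D$-module of its minimal extension to $P$. By \cite[Theorems 4.1 and 4.2]{Sc} the statement holds for the integral classes of bounded square, with $T^*P$ replaced by $\operatorname{Spec}\operatorname{Sym}F_{-1}\mathsf M$.

We apply this to the Tate twist of the vanishing cohomology $\ker\iota_*$. Then $F_{-1}\mathsf M$ is the lowest nonzero piece of the Hodge filtration, which by \cite{Sa} is $p_*\omega_{\cS/P}=T_P$. By hard Lefschetz $H^2(S,\Q)=\iota^*H^2(X,\Q)\oplus\ker\iota_*$. The first component of $\gamma$ is fixed by $\beta$, so the second has fixed square and bounded denominator. Thus, up to rescaling, $\Lambda_{k,\beta}$ is a finite cover of a union of components of Schnell's space. Finite covers extend over normal spaces by the theorem of Grauert and Remmert.
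\end{proof}

\begin{Def}
$\NL_{k,\beta}\in\Z$ is the intersection number of $\per_*[\overline\Lambda_{k,\beta}]$ with the zero section of $T^*P$.
\end{Def}

The boundary $\overline\Lambda_{k,\beta}\smallsetminus\Lambda_{k,\beta}$ has dimension less than $N=\dim P$. So the graph of a generic $\theta$ misses its image and is transverse to $\Lambda_{k,\beta}$. This gives the description \eqref{count}.

\section{Singular surfaces lose few 2-forms}\label{sing}
Fix an integer $A\ge1$. In this section \emph{bounded} means bounded in terms of $A$ and $(X,\cO(1))$, and $n$ is large in terms of the same data. For a reduced $S\in P$ with resolution $\nu\colon\tS\to S$, set
\begin{equation}\label{delta}
\delta(S)\ :=\ N-h^0(\omega_\tS)\ =\ \dim\ker\big(\nu^*\colon H^2(\cO_S)\to H^2(\cO_\tS)\big).
\end{equation}
The equality is Serre duality.

\begin{Thm}\label{strict}
Let $Z\subset P$ be an irreducible locally closed subvariety of codimension $c$, with $1\le c\le An$. Then the general $S\in Z$ is integral and has $\delta(S)<c$.
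\end{Thm}

The proof occupies the rest of the section. We use the \emph{adjoint ideal} $\fa\subset\cO_X$ of a reduced $S=\{s=0\}$ \cite[Section 9.3.E]{La}. A local section $f$ of $\cO(n)$ lies in $\fa(n)$ if and only if
$$
\omega_f\ :=\ \nu^*\Res(f\Omega/s)
$$
is holomorphic on $\tS$. By the exact sequence $0\to\cO_X\to\fa(n)\to\nu_*\omega_\tS\to0$, the subspace $H^0(\fa(n))\subset R_n$ has codimension $\delta(S)$. On a general hyperplane section $H$, the ideal $\fa$ restricts to the adjoint ideal of the curve $S\cap H$. Its colength there is the sum of the $\delta$-invariants of the singular points of this curve.

For a subscheme $Y$ of dimension at most 1 we write $\deg Y$ for the degree of its 1-cycle.

\begin{Lem}\label{hilb}
Let $e\ge1$ and $k\ge e^2$. If a subscheme $Y\subset X$ imposes at most $ek$ conditions on $R_k$, then $\dim Y\le1$ and $\deg Y\le e$.
\end{Lem}

\begin{proof}
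If not, a general hyperplane section $Y\cap H$ contains a finite subscheme of length $e+1$. This imposes independent conditions on forms of any degree $i\ge e$. So the Hilbert functions in projective space satisfy $h_Y(i)-h_Y(i-1)\ge h_{Y\cap H}(i)\ge e+1$ for $i\ge e$. Summing gives $h_Y(k)\ge(e+1)(k-e+1)>ek$.
\end{proof}

Let $S$ be a general point of $Z$. Let $W\subset R_n$ be the tangent space at $s$ to the cone over $Z$; it has codimension $c$. Let $\fj\subset\cO_S$ be the ideal generated by the partial derivatives of $s$.

\begin{Lem}\label{weak}
The surface $S$ is integral. For $f\in W$, the form $\omega_f$ is a section of the image of $\nu^*\Omega^2_X\to\omega_\tS$, and $\nu^*f$ is a section of $\fj\cdot\cO_\tS(n)$. In particular $W\subset H^0(\fa(n))$, so $\delta(S)\le c$ and $\deg V(\fa)\le A$.
\end{Lem}

\begin{proof}
Let $x$ be a general point of a component of $\operatorname{Sing}S$, and let $f\in W$. By generic smoothness there is an arc $(s_t,x_t)$ through $(s,x)$ with $\dot s_0=f$ and $x_t$ a singular point of $\{s_t=0\}$. Differentiating $s_t(x_t)=0$ gives $f(x)=0$. So by Lemma \ref{hilb} the singular locus has dimension at most 1, and $S$ is reduced.

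After shrinking $Z$, resolving the total space of its family of surfaces gives a simultaneous resolution. Locally along $\tS$, lift the tangent vector $f$ to a holomorphic vector field on this resolution, and let $\mathbf u$ be its image in $\nu^*T_X$. Differentiating $s_t\circ\nu_t=0$ gives $\nu^*f=-ds(\mathbf u)$, which lies in $\fj\cdot\cO_\tS(n)$. It also gives
\begin{equation}\label{contract}
\omega_f\ =\ -\Omega\big(\mathbf u,\,d\nu(\,\cdot\,),\,d\nu(\,\cdot\,)\big).
\end{equation}
This proves the claims about $f$, and $\deg V(\fa)\le A$ follows from Lemma \ref{hilb}.

Finally suppose $S=S_1+S_2$ with $d_i:=S_i\cdot H^2>0$. The Hodge index theorem on $H$ gives
$$
\deg V(\fa)\ \ge\ S_1\cdot S_2\cdot H\ \ge\ nd_1-\frac{d_1^2}{H^3}\ =\ \frac{d_1d_2}{H^3}\ \ge\ \frac n2\,,
$$
which is impossible for $n\gg0$.
\end{proof}

From now on we assume for a contradiction that $\delta(S)=c$, so that
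\begin{equation}\label{equal}
W\ =\ H^0(\fa(n)).
\end{equation}
Thus every global 2-form on $\tS$ has the special shape \eqref{contract}. To exploit this we need the global forms to generate the local ones. Vanishing theorems on $\tS$ do not give this, because $\omega_\tS$ has no positivity to spare. We gain the positivity by using \eqref{equal} to trade a small power of $s$ for sections of much lower degree.

\begin{Prop}\label{gg}
There is an $\epsilon>0$, depending only on $A$, such that $\fa(n-d)$ is globally generated for $d:=\lfloor\epsilon n/4\rfloor$.
\end{Prop}

\begin{proof}
Set $k:=\lfloor n/4\rfloor$ and let $\fb\subset\fa$ be the base ideal of $H^0(\fa(k))$. Multiplication by a general element of $R_{n-k}$ embeds $R_k/H^0(\fa(k))$ in $R_n/W$. So $V(\fb)$ imposes at most $An\le5Ak$ conditions on $R_k$. By Lemma \ref{hilb} it has dimension at most 1 and degree at most $5A$. Since $R_{n-k}\cdot H^0(\fa(k))\subset W$ by \eqref{equal}, Lemma \ref{weak} gives
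\begin{equation}\label{bj}
\fb\cdot\cO_\tS\ \subset\ \fj\cdot\cO_\tS.
\end{equation}
Blowing up further, we may assume that $\fj\cdot\cO_\tS$ is invertible. For rational $\epsilon\in(0,1)$ consider the multiplier ideal $\cJ:=\cJ(s^{1-\epsilon}\cdot\fb^{2\epsilon})$. It consists of the functions $f$ for which
\begin{equation}\label{L1}
|f|^2\,|s|^{-2(1-\epsilon)}\,|\fb|^{-4\epsilon}
\end{equation}
is locally integrable.

\smallskip
\textbf{Step 1: $\cJ\subset\fa$.} Fix a point of $\tS$. Choose \'etale coordinates $x,y,z$ near its image in $X$ such that $g:=\nu^*(\partial s/\partial z)$ generates $\fj\cdot\cO_\tS$. Let $\rho:=\nu^*(dx\wedge dy)/g$, so that $\omega_f$ is $\nu^*f\cdot\rho$ times a unit. Near our point in $\tS\times\{0\}\subset\tS\times\C$, define a map to $X$ by
$$
\Psi(u,w)\ :=\ \nu(u)+\big(0,\,0,\,w\,g(u)\big).
$$
Taylor's formula and \eqref{bj} give
$$
s\circ\Psi=wg^2\cdot(\text{unit}),\qquad|\fb\circ\Psi|\le\text{const}\cdot|g|,\qquad\Psi^*(dx\wedge dy\wedge dz)=g^2\rho\wedge dw.
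$$
In the coordinates $x,y,z$ the map $\Psi$ is algebraic and generically finite, so it pulls integrable densities back to integrable densities. Apply this to \eqref{L1} for $f\in\cJ$. The powers of $|g|$ cancel, since $4-4(1-\epsilon)-4\epsilon=0$. So the meromorphic form $(f\circ\Psi)\,\rho\wedge dw$ is locally $L^2$, and hence holomorphic. Setting $w=0$ in its coefficient shows that $\nu^*f\cdot\rho$ is holomorphic. Thus $f\in\fa$.

\smallskip
\textbf{Step 2: $\fa/\cJ$ has finite length for small $\epsilon$.} The formation of both ideals commutes with restriction to a general hyperplane section $H$. So it suffices to prove $\fa\subset\cJ$ on $H$, at each point $x$. There $\fb$ has colength at most $5A$, so it contains $\fm_x^{5A}$.

The germ of $S\cap H$ at $x$ has $\delta$-invariant at most $A$, so it belongs to one of finitely many equisingularity classes. It therefore has a log resolution, dominating the blow up of $x$, on which $\operatorname{ord}_E\fm_x\le\mu$ for every exceptional curve $E$. Here $\mu$ depends only on $A$. Fix $\epsilon<1/(10A\mu)$.

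Let $k_E$ be the discrepancy of $E$. If $f\in\fa$ then $\operatorname{ord}_Ef+k_E\ge\operatorname{ord}_Es$, so
$$
\operatorname{ord}_Ef+k_E+1\ >\ (1-\epsilon)\operatorname{ord}_Es+10A\epsilon\operatorname{ord}_E\fm_x.
$$
The strict transform of $S\cap H$ imposes no condition, since $1-\epsilon<1$. Hence $f\in\cJ(s^{1-\epsilon}\cdot\fm_x^{10A\epsilon})\subset\cJ$.

\smallskip
\textbf{Step 3.} We have $(1-\epsilon)n+2\epsilon k\le n-\epsilon n/2$. So Nadel vanishing \cite[Section 9.4.B]{La} gives $H^{>0}(\cJ(l))=0$ for $l>n-\epsilon n/2$. By Step 2 the same is true of $\fa(l)$. By Castelnuovo-Mumford regularity $\fa(l)$ is globally generated for $l\ge n-\epsilon n/2+4$. This includes $l=n-d$ when $n\gg0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strict}]
We first show that $S$ has isolated singularities. Suppose $\Gamma\subset\operatorname{Sing}S$ is an integral curve. It lies in $V(\fa)$, so it has degree at most $A$. Such curves form a bounded family, so $h^0(N_{\Gamma/X})$ is bounded. Let $\widetilde\Gamma\subset\tS$ be an integral curve which maps onto $\Gamma$.

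Since $S$ is general, $\Gamma$ and $\widetilde\Gamma$ extend to flat families over an \'etale neighbourhood of $S\in Z$. This gives a linear map $W\to H^0(N_{\Gamma/X})$. Take $f$ in its kernel. At a general point of $\widetilde\Gamma$, choose the vector field of Lemma \ref{weak} tangent to the family of curves $\widetilde\Gamma$. Then $\mathbf u$ is tangent to $\Gamma$, so it lies in the image of $d\nu$, and $\omega_f$ vanishes there by \eqref{contract}. By \eqref{equal}, the restriction map
$$
H^0(\omega_\tS)\ \longrightarrow\ H^0(\omega_\tS|_{\widetilde\Gamma})
$$
therefore has bounded rank. But $\nu$ is finite over the generic point of $\Gamma$. So by Proposition \ref{gg} some section of $\omega_\tS(-d)$ is not identically zero on $\widetilde\Gamma$. Multiplying it by $R_d$ shows that the rank is at least $d+1$. This is a contradiction for $n\gg0$.

Thus $S$ is normal. Let $x$ be a singular point, and choose $\tS$ so that $\fm_x\cdot\cO_\tS=\cO(-E)$ is invertible. Along a component of $E$ of multiplicity $e$, the pull back of a 2-form from $X$ vanishes to order at least $2e-1\ge e$. By Proposition \ref{gg} and \eqref{equal}, the stalk $G:=(\nu_*\omega_\tS)_x$ is generated by the $\omega_f$ with $f\in W$. So by Lemma \ref{weak} every element of $G$ is a section of $\omega_\tS(-E)$.

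Two general elements $y_1,y_2\in\fm_x$ generate $\cO(-E)$ near the curve $\nu^{-1}(x)$. Suppose $y_2\omega_1=y_1\omega_2$ with $\omega_i\in G$. Then $\omega_1/y_1=\omega_2/y_2$ is holomorphic near $\nu^{-1}(x)$, so $\omega_1\in y_1G$. Hence $y_1,y_2$ is a regular sequence on the torsion-free module $G$. A submodule of $\omega_{S,x}$ of finite colength and depth 2 is all of $\omega_{S,x}$. We conclude that $\fa=\cO_X$, so $c=\delta(S)=0$, a contradiction.
\end{proof}

\section{Twisted sheaves and their virtual cycle}\label{twist}
\subsection*{Rank 0 sheaves}
Fix $\beta$ and $m$, and set $v:=(1,0,-\beta,-m)-\ch(\cO(-n))$. For a pure 2-dimensional sheaf $F$, let $\Div F$ be its support counted with multiplicities. In flat families this is a relative Cartier divisor. It is additive in exact sequences and commutes with base change \cite{KnM}.

Let $M$ be the moduli space of pure slope semistable sheaves with $\ch(F)=v$ and $\Div F\in P$.

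\begin{Thm}[\cite{FT1,FT2,LLPZ}]\label{FT}
For $n\gg0$ each such sheaf is stable, and has the form $T\otimes I_C/I_S$ for a unique torsion line bundle $T$ and unique $C\subset S$ with $C\in I_m(X,\beta)$ and $S\in P$. This makes $M$ a disjoint union of $\tau$ bundles over $I_m(X,\beta)$ with fibre $\mathbb P^{\chi_m-1}$.
\end{Thm}

\begin{proof}
This is \cite[Theorems 1 and 3.1]{FT1}, restricted to the sheaves with $\Div F\in P$. By \cite[Section 3.1]{FT2} it needs only the hypothesis called (wBG) there, which we now check.

In the half plane of tilt stability conditions used in \cite{LLPZ}, the numerical walls for $v$ are semicircles with centre $b_0=-\frac n2-\frac{H\cdot\beta}{nH^3}$. The hypothesis says that there are no semistable objects of class $v$ on a certain one of these, of radius $\frac n2-\frac1{4H^3}+O(\frac1n)$. Suppose there is one on the semicircle of radius $\alpha$. Applying \cite[Theorem 1.1]{LLPZ} at its highest point gives
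$$
\alpha^2\ \ge\ \frac{6\ch_3^{b_0H}(v)}{nH^3}-6\mathsf C\ =\ \frac{n^2}4+O(1),
$$
with $\mathsf C$ depending only on $(X,H)$. So $\alpha\ge\frac n2+O(\frac1n)$, as required.
\end{proof}

By Behrend's theorem \cite{Be}, the DT invariant \cite{Th} of $M$ is therefore
\begin{equation}\label{DTM}
\deg[M]^\vir\ =\ \tau\,(-1)^{\chi_m-1}\chi_m\,I_{m,\beta}.
\end{equation}

\subsection*{Twists}
From now on we work in the analytic category. Let $a$ be a \v Cech 2-cocycle of holomorphic functions. An \emph{$a$-twisted sheaf} is a collection of coherent sheaves on the open sets of the cover, with gluing maps satisfying $\phi_{ij}\phi_{jk}\phi_{ki}=\exp(2\pi ia_{ijk})$. Flatness, purity and $\Div$ are local, so they make sense for twisted sheaves. For two such sheaves $\RHom(F,F')$ is untwisted.

Writing $a$ as the coboundary of a continuous cochain untwists everything topologically. So a twisted line bundle has a first Chern class. By the exponential sequence,
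\begin{equation}\label{lb}
\text{there is an $a$-twisted line bundle with $c_1=-\gamma$}\iff\gamma^{0,2}=[a],
\end{equation}
and it is unique if $H^1(\cO)=0$. Similarly, take a twisted sheaf with compact support in an open subset of $X$. Its derived tensor product with the continuous functions defines a class in the topological K-theory of $X$. So it has a Chern character in $H^*(X,\Q)$, which is locally constant in flat families.

To use the deformation theory of sheaves on the 3-fold we must extend the twist off the surface. For this we replace $P$ by an affine variety. Let $Q\subset P\times P^\vee$ be the complement of the incidence divisor; it is a $\C^N$-bundle over $P$. Set
$$
B\ :=\ Q\times_PT^*P,\qquad K\ \subset\ Q\ \subset\ B,
$$
where $Q$ is the zero section and $K$ is the image of a $C^\infty$ section $P\to Q$. A point $b\in B$ determines a surface $S_b$ and a class $\xi_b\in H^2(\cO_{S_b})$.

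\begin{Lem}\label{gerbe}
There is a 2-cocycle $a$ on an open neighbourhood $\cN\subset X\times B$ of the universal surface such that $[a_b|_{S_b}]=\xi_b$ for all $b\in B$. We may take $\cN$ to be pulled back from $X\times Q$, and $a$ to be linear on the fibres of $B\to Q$.
\end{Lem}

\begin{proof}
Let $\cS_Q\subset X\times Q$ be the universal surface. Since $Q$ is Stein, $H^2(\cS_Q,T_P)=H^0(Q,T^*P\otimes T_P)$. We must extend the identity element of this group to a neighbourhood $\cN'$ of $\cS_Q$. The obstruction lies in $H^3(\cN',T_P(-\cS_Q))$.

Recall that a function is \emph{strongly 3-convex} if its Levi form has at most two nonpositive eigenvalues. A space is \emph{strongly 3-complete} if it has an exhaustion which is locally the restriction of such a function. Coherent sheaves on it then have no $H^3$ \cite{AG}. By \cite[Theorem 1]{De}, a strongly 3-complete subvariety has a strongly 3-complete neighbourhood. So it suffices to show that $\cS_Q$ is strongly 3-complete.

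Fix a K\"ahler metric on $X$. For each $S\in P$ there is a function on $X$ whose Laplacian is positive along $S$, since any function of mean zero is a Laplacian. A partition of unity on $P$ gives a function $u$ on $X\times P$ whose fibrewise Laplacian is positive along $\cS$. So there its Levi form has a positive direction tangent to $X$. Let $\psi$ be a strictly plurisubharmonic exhaustion of $Q$. If $\lambda$ is convex and increases fast enough, then $u+\lambda\circ\psi$ is an exhaustion which is strongly 3-convex along $\cS_Q$.
\end{proof}

\subsection*{The virtual cycle}
The following result is proved in Appendix \ref{app}. We map $M$ to $P$ by $\Div$.

\begin{Thm}\label{moduli}
There is a Hausdorff complex space $\tM\to B$ with the following properties. Its points are distinct isomorphism classes of pairs $(b,F)$, where $F$ is a simple pure $a_b$-twisted sheaf with compact support in $\cN_b$.
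\begin{enumerate}
\item[(a)] Locally $\tM$ carries a universal family $\cF$. Any flat family of twisted sheaves with proper support, one of whose fibres lies in $\tM$, is pulled back near that fibre by a unique map over $B$.
\item[(b)] The restriction of $\tM$ to $Q$ is an open neighbourhood of $M\times_PK$ in $M\times Q$.
\item[(c)] There is a perfect obstruction theory on $\tM/B$ with virtual tangent complex $\big(\tau^{[1,2]}R\pi_*\RHom(\cF,\cF)\big)[1]$, where $\pi$ is the projection to $\tM$. Over $Q$ it is the usual one of $M$.
\end{enumerate}
\end{Thm}

We discard the connected components which miss $M\times_PK$. Then all sheaves in $\tM$ have Chern character $v$, and $\Div$ maps $\tM$ to $P$. We use the Behrend-Fantechi virtual cycle \cite{BF} in Borel-Moore homology. For its construction on complex spaces and its compatibility with base change see \cite[Appendix A]{Pa}. By Serre duality $[\tM]^\vir$ has complex dimension $\dim B$.

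Let $\cM\subset\tM$ be the subspace where $\Div F=S_b$. It is the preimage of the diagonal $\Delta_P\subset P\times P$, so it carries the class
$$
[\cM]^\vir\ :=\ \Delta_P^!\,[\tM]^\vir
$$
of dimension $\dim B-N=\dim Q$. The preimage of $K$ in $\cM$ is the compact set $M\times_PK$. So after shrinking $\tM$ there is an open neighbourhood $B_0$ of $K$ such that the projection
$$
\phi\colon\cM\longrightarrow B_0
$$
is proper, and restricts to $M\times_PQ$ over $Q\cap B_0$. By Poincar\'e duality we regard $\zeta:=\phi_*[\cM]^\vir$ as an element of $H^{2N}(B_0,\Q)$.

\begin{Lem}\label{degree}
$\int_K\zeta=\deg[M]^\vir$.
\end{Lem}

\begin{proof}
By base change $[\tM]^\vir$ restricts to $[M]^\vir\times[Q]$ over $Q$. Gysin maps commute with each other and with proper push forward. So the restriction of $\zeta$ to $Q\cap B_0$ is the pull back of $\Div_*[M]^\vir\in H_0(P)=H^{2N}(P)$. Finally $K$ maps diffeomorphically to $P$.
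\end{proof}

\section{Only smooth surfaces contribute}\label{smooth}
Let $\cM^\circ\subset\cM$ be the open set lying over $U$. By Remmert's theorem $\phi(\cM\smallsetminus\cM^\circ)$ is an analytic subset of $B_0$.

\begin{Prop}\label{small}
For $n\gg0$, after shrinking $B_0$, we have $\dim\phi(\cM\smallsetminus\cM^\circ)<\dim Q$.
\end{Prop}

\begin{proof}
We give two bounds on the twists that occur on a fixed surface. For $y\in Q$ lying over $S\in P$, let $\cM_y$ be the fibre of $\cM\to Q$. Thus $\phi(\cM_y)\subset H^2(\cO_S)$.

\smallskip
\textbf{First bound.} Take $y\in K$ and an untwisted point $F=T\otimes I_C/I_S$ of $\cM_y$. Consider the derivative $T_F\cM_y\to H^2(\cO_S)$ of $\phi$. Its kernel is the kernel of $T_FM\to T_SP$. The projective space fibres of $M\to I_m(X,\beta)$ are embedded linearly in $P$. So this kernel injects into $T_CI_m(X,\beta)$, whose dimension is bounded independently of $n$.

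Now let $\xi$ be in the image. The obstruction to deforming $F$ along the first order twist $\xi$ is $[a_{(y,\xi)}]\cdot\mathrm{id}_F\in\Ext^2_X(F,F)$, so this class vanishes. Tensoring by $T^{-1}(n)$, we find that cup product with $\xi$ is zero as a map $H^0((I_C/I_S)(n))\to H^2((I_C/I_S)(n))$. Compose this with the inclusion $(I_C/I_S)(n)\subset\omega_S$. We see that $\xi\in H^0(\omega_S)^*$ annihilates $H^0((I_C/I_S)(n))$. This subspace has codimension at most $h^0(\cO_C(n))=nH\cdot\beta+m$.

Hence $\dim T_F\cM_y\le An$ for an integer $A$ independent of $n$. Fibre dimension is upper semicontinuous and $\phi$ is proper. So after shrinking $B_0$,
\begin{equation}\label{first}
\dim\cM_y\ \le\ An\qquad\text{for all }y\in Q.
\end{equation}

\textbf{Second bound.} Suppose $S$ is integral, and let $F\in\cM_y$ have twist $\xi$. Since $F$ is pure with $\Div F=S$, it is a twisted sheaf of rank 1 on $S$. So $(\nu^*F)^{**}$ is a twisted line bundle on $\tS$. By \eqref{lb}, $\nu^*\xi$ lies in the image of the countable group $H^2(\tS,\Z)$. Then \eqref{delta} gives
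\begin{equation}\label{second}
\dim\phi(\cM_y)\ \le\ \delta(S).
\end{equation}

By Theorem \ref{strict} and Noetherian induction, $P\smallsetminus U$ is a finite union of irreducible strata $Z$ of two kinds. Either $\operatorname{codim}Z>An$, or every $S\in Z$ is integral with $\delta(S)<\operatorname{codim}Z$. By \eqref{first} or \eqref{second} respectively, $\dim\phi(\cM_y)<\operatorname{codim}Z$ for all $y$ over $Z$. This proves the claim.
\end{proof}

For $j\ge0$ let
$$
\cH_j\ \longrightarrow\ \Lambda_{m-j,\beta}\times_{T^*P}B_0
$$
be the relative Hilbert scheme of $j$ points on the universal surface. It is smooth and proper with connected fibres, over a manifold of dimension $\dim Q$. Let $h_j$ be the Euler number of its fibre $\Hilb^jS$.

\begin{Prop}\label{open}
The space $\cM^\circ$ is an open subset of $\bigsqcup_j\cH_j$. On $\cM^\circ\cap\cH_j$ the virtual cycle is the Euler class of a rank $2j$ bundle, which has degree $h_j$ on each fibre $\Hilb^jS$ contained in $\cM^\circ$.
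\end{Prop}

\begin{proof}
Take a flat family of pure twisted sheaves whose divisor $\mathcal D$ is smooth over the base. The equation of $\mathcal D$ kills it at the generic points of the fibres, and so everywhere by flatness and purity. Thus it is a family of rank 1 torsion-free twisted sheaves on $\mathcal D$. The canonical map to its determinant writes it as $I_{\mathcal Z}\otimes\cL$. Here $\cL$ is a twisted line bundle and $\mathcal Z$ is a flat family of subschemes of some length $j$.

Let $c_1(\cL)=-\gamma$. By Grothendieck-Riemann-Roch the fibres have Chern character
\begin{equation}\label{GRR}
\Big(0,\ nH,\ -\iota_*\gamma-\tfrac12n^2H^2,\ \tfrac12\gamma\cdot(\gamma+K_S)-j+\tfrac16n^3H^3\Big).
\end{equation}
This equals $v$ exactly when $(S,\gamma)\in\Lambda_{m-j,\beta}$.

Now apply \eqref{lb} over small Stein bases, together with Theorem \ref{moduli}(a). We find that near $\cM^\circ$ the space $\tM$ is the relative Hilbert scheme over the locus of $(b,S)\in B\times U$ cut out by the $N$ equations
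$$
[a_b|_S]\ =\ \gamma^{0,2}\ \in\ H^2(\cO_S).
$$
When $S=S_b$ the left hand side is $\xi_b$. So nearby the equations express $\xi_b$ as a function of the remaining coordinates $(y,S)\in Q\times U$. Hence $\tM$ is smooth there, and is transverse to the diagonal $S=S_b$. This gives a local isomorphism $\cM^\circ\to\bigsqcup\cH_j$, which is injective because $\cL$ is determined by $\gamma$.

Since $\tM$ is smooth of dimension $\dim B+2j$, its virtual cycle is the Euler class of an obstruction bundle $\mathrm{Ob}$ of rank $2j$. We compute its K-theory class on a fibre $\Hilb^jS$, modulo trivial bundles. Write $\mathcal T$ for the tangent bundle of this fibre. The line bundle $\cL$ cancels from the outer terms of the standard triangle
$$
\iota_*\RHom_S(I_{\mathcal Z},I_{\mathcal Z})\longrightarrow\RHom_X(\cF,\cF)\longrightarrow\iota_*\RHom_S(I_{\mathcal Z},I_{\mathcal Z}\otimes K_S)[-1].
$$
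The trace-free parts of these terms push down to $\mathcal T[-1]$ and $\mathcal T^*[-2]$ respectively. So the virtual tangent bundle is $\mathcal T-\mathcal T^*$. It also equals $\mathcal T-\mathrm{Ob}$. Thus $c_{2j}(\mathrm{Ob})=c_{2j}(\mathcal T^*)$, which has degree $h_j$.
\end{proof}

\section{Taking limits}\label{limits}
Since $\phi$ is proper, $\cM^\circ\cap\cH_j$ is closed in $\cH_j$ as well as open. So it is a union of connected components. We must show that it includes all those which contribute to $\NL_{m-j,\beta}$, even if their closures meet the zero section only over singular surfaces.

Let $Y$ be a connected component of the normal space $\overline\Lambda_{m-j,\beta}\times_{T^*P}B_0$. Its part $Y^\circ$ over $U$ is connected too.

\begin{Prop}\label{limit}
If the image of $Y$ in $B_0$ meets $K$, then $\cH_j|_{Y^\circ}\subset\cM^\circ$.
\end{Prop}

\begin{proof}
It suffices to find one point of $\cH_j|_{Y^\circ}$ in $\cM^\circ$. Choose a disc $\Delta\to Y$, with coordinate $t$, sending $0$ to a point over $K$ and $\Delta^*$ into $Y^\circ$. We get a family of surfaces $\cS_\Delta$ which is smooth over $\Delta^*$, and a cocycle $a$ which vanishes at $t=0$. Over $\Delta^*$ we have a monodromy invariant class $\gamma$ with $\gamma^{0,2}=[a]$. After a finite base change there is a projective semistable model $f\colon\cY\to\cS_\Delta$, an isomorphism over $\Delta^*$.

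\smallskip
\textbf{Extending the line bundle.} The smooth fibres have $H^1(S,\Z)=0$, so $\gamma$ comes from a unique class in $H^2(\cY\smallsetminus\cY_0,\Z)$. The obstruction to extending it over $\cY$ lies in $H^3(\cY,\cY\smallsetminus\cY_0;\Z)=H_3(\cY_0,\Z)$. It is torsion by the local invariant cycle theorem \cite{Cl}. But $\operatorname{Sing}\cY_0$ has real dimension at most 2, so
$$
H_3(\cY_0,\Z)\ \subset\ H_3^{BM}(\cY_0^{\mathrm{sm}},\Z)\ =\ H^1(\cY_0^{\mathrm{sm}},\Z)
$$
is torsion-free. Hence $\gamma$ extends to $\cY$.

The difference $\gamma^{0,2}-f^*[a]\in H^2(\cO_\cY)$ is a section of the second direct image of $\cO_\cY$ on $\Delta$. This sheaf is locally free \cite{St}, and the section vanishes on $\Delta^*$, so it is zero. By \eqref{lb} there is a twisted line bundle $\cL$ on $\cY$ with $c_1(\cL)=-\gamma$.

Shrinking $\Delta$, let $\mathcal Z\subset\cY$ be a union of $j$ disjoint sections. Let $\mathcal G$ be the double dual of $f_*\cL$ on the Gorenstein 3-fold $\cS_\Delta$. It satisfies Serre's condition $S_2$, so its central fibre is pure. Let $\cF\subset\mathcal G$ be the $t$-saturation of $f_*(I_{\mathcal Z}\otimes\cL)$. Then $\cF$ and $\mathcal G/\cF$ are flat over $\Delta$. So $\cF_0\subset\mathcal G_0$ is a pure \emph{untwisted} sheaf, with $\Div\cF_0=S_0$.

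\smallskip
\textbf{Making the limit semistable.} We run Langton's algorithm. If $\cF_0$ is not slope semistable, let $G$ be its quotient by its maximal destabilising subsheaf, and replace $\cF$ by $\cF^1:=\ker(\cF\to G)$. Its central fibre is an extension of two pure sheaves, so is pure.

Suppose this produces an infinite chain $\cF\supset\cF^1\supset\cF^2\supset\cdots$. The proof of \cite[Theorem 2.B.1]{HL} shows that the maps
$$
t\colon\cF^l/\cF^{l+1}\longrightarrow\cF^{l+1}/\cF^{l+2}
$$
are eventually isomorphisms. This part of that proof involves only the central fibres, so the twist plays no role. After discarding finitely many steps, $\cF/\cF^l$ is therefore flat over $\C[t]/t^l$ for every $l$, with central fibre $G$.

Set $D:=\Div G$, so that $0<D<S_0$. The divisors of $\cF/\cF^l$ and $\cF^l/t^l\cF$ lift the map $\Delta\to P$, modulo $t^l$, through the addition map
$$
|D|\times|S_0-D|\ \longrightarrow\ P.
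$$
This holds for all $l$, so $\Delta$ lands in the closed image of the addition map. That contradicts the integrality of $S_t$ for $t\ne0$.

So we may assume $\cF_0$ is slope semistable. By \eqref{GRR} it has Chern character $v$, and hence lies in $M$. By Theorem \ref{moduli}(a), $\cF_t$ lies in $\cM$ for small $t$. For $t\ne0$ it is a point of $\cH_j|_{Y^\circ}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{small} and \ref{open}, $\phi(\cM)$ has dimension at most $\dim Q$, and its part over $P\smallsetminus U$ has strictly smaller dimension. So $\phi_*[\cM]^\vir$ is an analytic cycle, determined by its restriction over $U$. By Proposition \ref{open},
$$
\zeta\ =\ \sum_jh_j\sum_Y\,[Y].
$$
Here $Y$ runs over the components with $\cH_j|_{Y^\circ}\subset\cM^\circ$, and $[Y]$ denotes the push forward of its fundamental cycle to $B_0$. By Proposition \ref{limit} all other components miss $K$, so they contribute nothing to $\NL_{m-j,\beta}$. In particular $\NL_{m-j,\beta}=0$ for $2j>An$, by \eqref{first}.

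Under $B\to T^*P$ the set $K$ maps diffeomorphically to the zero section. So integrating over $K$, and using Lemma \ref{degree} and \eqref{DTM}, we get
\begin{equation}\label{coeff}
\tau\,(-1)^{\chi_m-1}\chi_m\,I_{m,\beta}\ =\ \sum_{j\ge0}h_j\,\NL_{m-j,\beta}.
\end{equation}

Choose $m_0\le m$ such that $I_k(X,\beta)$ is empty for all $k\le m_0$. Take $n$ large enough that the above applies with $m$ replaced by each of $m_0,\dots,m$. For $m_0$ the space $\cM$ is empty, so Proposition \ref{limit} gives $\NL_{k,\beta}=0$ for all $k\le m_0$. Thus \eqref{coeff} holds with $m$ replaced by any $k\le m$. The theorem now follows from G\"ottsche's formula \cite{Go},
\[
\sum_jh_jq^j\ =\ \prod_{i\ge1}(1-q^i)^{-e_n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
By \cite{FT3}, made unconditional in \cite[Theorem 1.3]{LLPZ}, each $\mathsf J(v)$ of rank at least 0 is a universal polynomial in finitely many rank 1 invariants. Each of these has the form $\tau I_{m,\beta}$. Since $\chi_m\ne0$ for $n\gg0$, equation \eqref{coeff} writes it as a finite linear combination of Noether-Lefschetz numbers. Finally the $I_{m,\beta}$ determine the stable pair invariants by \cite{Br}, and these determine the Gromov-Witten invariants by \cite{Pa}.
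\end{proof}

\appendix
\section{Moduli spaces}\label{app}
Here we prove Theorem \ref{moduli}. The twists are not torsion, so there are no twisted vector bundles from which to build Quot schemes. We use Kuranishi's method for superconnections instead; see \cite{We} for the untwisted case on a compact manifold. The extra point is that our twist exists only near the support of the sheaf.

\subsection*{Superconnections}
Fix a point $(b_0,F)$ of $M\times_PK$, and work with the germ of $B$ at $b_0$. Let $(E,d)$ be a finite locally free resolution of $F$ on $X$. Set
$$
\fg:=A^{0,\bullet}(X,\mathcal End^\bullet E),\qquad D_0:=\dbar+d.
$$
Then $(\fg,[D_0,\,\cdot\,])$ is an elliptic complex with cohomology $\Ext^\bullet(F,F)$.

Shrink $\cN$ to a product $V\times B$, with $V$ a neighbourhood of $\operatorname{supp}F$. Using a partition of unity on $V$, write
$$
2\pi ia_{ijk}=f_{ij}+f_{jk}+f_{ki},\qquad\dbar f_{ij}=\alpha_i-\alpha_j,\qquad c:=\dbar\alpha_i.
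$$
These are smooth on $V$, holomorphic in $b$, and zero at $b_0$. The $(0,2)$-form $c$ is defined on all of $V$.

Let $(T,0)\to(B,b_0)$ be a germ of a complex space. Let $x\in\fg^1$ depend holomorphically on $T$ and vanish at $0$. Suppose $D:=D_0+x$ satisfies
\begin{equation}\label{MC}
D^2\ =\ c\quad\text{on a neighbourhood $V'\Subset V$ of }\operatorname{supp}F.
\end{equation}
Then each $D-\alpha_i$ has square zero. So it is locally gauge equivalent to the Dolbeault operator of a holomorphic complex; see \cite{Bl} or \cite[Theorem 5.3]{BSW}. The proof removes one $d\bar z_l$ at a time by solving linear Cauchy-Riemann equations. This is done by Neumann series, so it works with coefficients in a commutative Banach algebra, and hence over $T$. At $0\in T$ the holomorphic complex is $E$, so it resolves a $T$-flat coherent sheaf. The functions $e^{f_{ij}}$ glue these sheaves into an $a$-twisted deformation of $F$.

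For Artinian $T$ this identifies solutions of \eqref{MC} on $V'$, modulo gauge, with twisted deformations of $F$. Indeed, locally the twist can be removed and this is the usual description of deformations of a sheaf \cite{FIM}; both sides satisfy descent.

\subsection*{Charts}
Let $c'$ be $c$ multiplied by a cut-off function which is 1 on $V'$ and has compact support in $V$. Then $\lambda:=\dbar c'$ is a $(0,3)$-form supported where $E$ is exact. Near its support choose a $C^\infty$ homotopy $h$ with $[d,h]=1$. Let $d_x$ be the component of $D$ of form degree 0. Then $u:=[d_x,h]$ is invertible for small $x$. On all of $X$ define
$$
\Phi(x,b)\ :=\ D^2-c'-\lambda\,hu^{-1}\ \in\ \fg^2.
$$
On $V'$ the equation $\Phi=0$ is \eqref{MC}.

The last term restores the Bianchi identity. Let $\Phi_0=d_x^2$ be the component of $\Phi$ of form degree 0. Since $\lambda$ has top degree and $[d_x,u]=[\Phi_0,h]$,
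$$
[D,\Phi]\ =\ \lambda\big([d_x,hu^{-1}]-1\big)\ =\ \lambda\,hu^{-1}[\Phi_0,h]u^{-1}.
$$
So $[D_0,\Phi]=\ell\,\Phi$, for a linear operator $\ell$ of order zero which vanishes at $(0,b_0)$.

Let $\Pi$ be the harmonic projection of $\fg$, and let $\mathsf G$ be the homotopy between $1$ and $\Pi$ given by Hodge theory. For small harmonic $e\in\Ext^1(F,F)$, the implicit function theorem in Sobolev spaces solves
$$
x+\mathsf G\big(\Phi(x,b)-[D_0,x]\big)\ =\ e
$$
holomorphically in $(e,b)$. The solution is smooth, since $\mathsf G$ gains a derivative. It has $\mathsf Gx=0$ and $\Pi x=e$, so $\mathsf G\Phi=0$. Therefore $\Phi=\Pi\Phi+\mathsf G\ell\,\Phi$, or
$$
\Phi\ =\ (1-\mathsf G\ell)^{-1}\kappa,\qquad\kappa(e,b):=\Pi\Phi\in\Ext^2(F,F).
$$
So $\Phi$ vanishes over the complex space $T:=\kappa^{-1}(0)$, and we get a twisted deformation $\cF$ of $F$ over $T$.

This deformation is formally universal. The tangent space of $T/B$ at $0$ is $\Ext^1(F,F)$. Given an Artinian point of $T$ and a small extension over $B$, lift $e$ arbitrarily. Then $\kappa$ is the obstruction to lifting the point, and the class of $\Phi|_{V'}$ is the obstruction to lifting the sheaf. These agree, because restriction to $V'$ is an isomorphism on $\Ext^2(F,F)$. So $T$ is a hull, and it is universal since $F$ is simple.

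\subsection*{Obstruction theory}
After shrinking $T$ all fibres of $\cF$ are simple and pure. The complex $\RHom(\cF,\cF)$ is untwisted, perfect and self-dual, and extends by zero to $X\times T$. So by Serre duality its push down has line bundles as cohomology in degrees 0 and 3, and its truncation $\tau^{[1,2]}$ is perfect.

As in \cite[Section 4]{HT}, the Atiyah class of $\cF$ gives a map
$$
\big(\tau^{[1,2]}R\pi_*\RHom(\cF,\cF)\big)^\vee[-1]\ \longrightarrow\ \mathbb L_{T/B}
$$
to the truncated cotangent complex. (See \cite{BuF} for Atiyah classes on complex spaces.) Composing it with the Kodaira-Spencer class of a square-zero extension over $B$ gives the obstruction to extending the sheaf. These constructions use only kernels on the parameter spaces, so they are unaffected by a twist pulled back from $\cN$.

By the criterion of \cite[Theorem 4.5]{BF}, this map is an obstruction theory at a point of $T$ if and only if $\cF$ is formally universal there. The first condition is the vanishing of two cohomology sheaves of a cone, so it is open. We shrink $T$ so that both hold everywhere.

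\subsection*{Gluing}
Let $\cF'$ be another flat family with proper support, over $T'\to B$. Take a point of $T\times_BT'$ at which the fibres of $\cF$ and $\cF'$ are isomorphic. Near it, $R\pi_*\RHom(\cF,\cF')$ has a minimal free model $\cO\to\cO^r\to\cdots$. The zero locus of the first map is the subspace over which the two families are isomorphic. By formal universality its projection to $T'$ is an isomorphism on completed local rings, and so a local isomorphism. This gives (a).

Applying this to pairs of charts, we glue finitely many of them into a space $\tM$ containing $M\times_PK$. The obstruction theories glue too. Indeed the local universal families are isomorphic up to scalars, whose effect on the Atiyah class is removed by the truncation. Over $Q$ the cocycle is zero, so GAGA and the openness of stability give (b) and the rest of (c).

Finally, the pairs of distinct points which cannot be separated form a closed subset of $\tM\times\tM$, because the diagonal is locally closed. Such a pair $F,F'$ lies over a single point of $B$, and $\Hom(F,F')\ne0$ by semicontinuity. By stability they cannot both lie in the compact set $M\times_PK$. So this set has a Hausdorff neighbourhood, which we take as $\tM$. \hfill$\square$

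\end{document}
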